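\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{introex}{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\im}{Im}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
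\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bS}{{\bf S}}
\newcommand{\ZZ}{\mathbb Z}

\title{Completeness of the geometric model and stability conditions for Ginzburg algebras of $n$-angulated surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Curves in an $n$-angulated marked surface give rise to modules over its relative Ginzburg algebra. We prove a converse, for every marked surface and every $n\geq 3$: a finite dimensional nilpotent dg module with no self-extensions in degrees $\leq 2-n$ is a direct sum of modules coming from curves. The bound is optimal. In particular, all spherical and exceptional objects come from embedded arcs. We then show that every locally finite stability condition is, after a rotation, supported on the heart of a graph in the surface, and thus comes from a quadratic differential.

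As an application, the space of stability conditions of the $3$-Calabi--Yau category of a triangulated surface with nonempty boundary is connected. Examples show that connectedness can fail for a closed surface, and for each $n\geq 4$.
\end{abstract}

\tableofcontents

\section{Introduction}

A decomposition of a marked surface into $n$-gons determines a dg algebra, its relative Ginzburg algebra. In \cite{Chr21}, Christ constructs modules over this algebra from curves and computes morphisms between them from intersections. This geometric model is partial: it supplies objects, but gives no way of recognizing them. For instance, it leaves open whether a spherical object has to come from a curve. A similar gap exists for stability conditions. Quadratic differentials account for certain components of the space of stability conditions \cite{BS15,KQ20,CHQ23,CHQ24}, but further components had not been ruled out.

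This paper closes both gaps for finite dimensional nilpotent modules over a field. There are two main steps. First, the Koszul dual of the Ginzburg algebra is the quotient of a gentle algebra by one regular element, and the obstructions to lifting an object to the gentle algebra lie in negative degrees. Second, over the gentle algebra, Harder--Narasimhan filtrations create no crossings between curves. This produces a triangulation by stable objects, which we simplify by flips until the simple objects of the heart appear.

We fix the setting in Section~\ref{sec:1.1} and state the results in Sections~\ref{sec:1.2} and~\ref{sec:1.3}. Earlier work is discussed in Section~\ref{sec:1.4}.

\subsection{Ginzburg algebras of $n$-angulated surfaces}\label{sec:1.1}

Let $(\bS,M)$ be a marked surface, possibly closed and possibly with punctures. Let $\cT$ be the $n$-valent graph dual to an ideal $n$-angulation, where $n\geq 3$. We treat two cases at once.
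\begin{itemize}
\item In the \emph{relative case}, $\mathscr G$ is the relative Ginzburg algebra $\mathscr G_\cT$ of \cite[Section 3.3]{Chr21}. The vertices of its quiver are the edges of $\cT$.
\item In the \emph{non-relative case}, $\mathscr G$ is the quotient of $\mathscr G_\cT$ by the idempotents of the external edges. We assume that $\cT$ has an internal edge.
\end{itemize}
Let $\cC\subset\mathcal D(\mathscr G)$ be the thick subcategory generated by the simple modules at the vertices of the quiver. If there are no punctures, $\cC$ is the whole finite dimensional derived category. For $n=3$ and no punctures, the non-relative category is the $3$-Calabi--Yau category studied by Bridgeland--Smith \cite{BS15}.

\subsection{Completeness of the geometric model}\label{sec:1.2}

Each graded arc $\gamma$, and each graded closed curve with a local system, defines an object $M_\gamma\in\cC$. These are the curve objects with local value $k$ of the geometric model, which we write down as explicit complexes in Section~\ref{sec:curves}. The curves need not be pure in the sense of \cite{Chr21}.

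\begin{introthm}[Theorem~\ref{thm:lift}]\label{intro1}
Let $X\in\cC$ satisfy $\Ext^i(X,X)=0$ for all $i\leq 2-n$. Then $X$ is a direct sum of objects $M_\gamma$, and the graded curves and local systems are uniquely determined.
\end{introthm}

The hypothesis holds for every object without negative self-extensions, and hence for every object in the heart of any t-structure. It cannot be weakened to $i<2-n$, see Example~\ref{ex:sharp}. The morphisms between arcs are again given by intersections, without a purity assumption (Proposition~\ref{prop:homC}). We also obtain the converse of the basic examples in \cite[Section 1.2]{Chr21}.

\begin{introex}[Corollary~\ref{cor:sph}]
Suppose that $\Ext^*(X,X)$ is $k$ or $k\oplus k[-d]$ with $d\geq 1$. Then $X\simeq M_\gamma$ for an embedded arc $\gamma$ with distinct endpoints, and one of the following holds.
\begin{enumerate}[(1)]
\item Both endpoints are vertices of $\cT$, and $X$ is $n$-spherical.
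\item One endpoint is a vertex of $\cT$, the other lies on $\partial\bS$, and $X$ is exceptional.
\item Both endpoints lie on $\partial\bS$, and $X$ is $(n-1)$-spherical.
\end{enumerate}
\end{introex}

\subsection{Stability conditions}\label{sec:1.3}

Let $\Stab(\cC)$ be the space of all locally finite stability conditions on $\cC$. An S-graph is a spine of the surface made of graded arcs, all of whose corners have positive degree (Definition~\ref{def:S}). Its arcs are the simple objects of a finite length heart $\cH_\cS\subset\cC$.

\begin{introthm}[Theorem~\ref{thm:stab}]\label{intro2}
Let $(Z,\cP)\in\Stab(\cC)$. For all $\theta\in\mathbb R$ outside a countable set, the heart $\cP((\theta,\theta+1])$ equals $\cH_\cS$ for an S-graph $\cS$.
\end{introthm}

An S-graph with a vector in the upper half-plane for each edge is the horizontal strip decomposition of a quadratic differential \cite{HKK17,CHQ23}. Theorem~\ref{intro2} therefore says that every stability condition comes from a quadratic differential. It also shows that the support property is automatic. Connectedness becomes a question about graphs in the surface.

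\begin{introthm}[Theorem~\ref{thm:conn}]\label{intro3}
Consider the non-relative case.
\begin{enumerate}[(1)]
\item If $n=3$ and $\partial\bS\neq\emptyset$, then $\Stab(\cC)$ is connected.
\item For each $n\geq3$ there is an $n$-angulated surface for which $\Stab(\cC)$ is disconnected. For $n=3$ it is the once-punctured torus. For $n\geq 4$ it is an unpunctured torus with one boundary component.
\end{enumerate}
\end{introthm}

Thus, for unpunctured triangulated surfaces, the component described in \cite{BS15,KQ20} is the entire space, which is then simply connected by \cite{KQ20}. Connectedness for these categories is recorded as unknown in \cite[Section 4]{KSW26}.

We do not determine the set of components outside case (1). We also do not treat $n=2$ or coefficients in ring spectra. In the presence of punctures, our potential is that of \cite{Chr21}, not the non-degenerate one used in \cite{BS15}.

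\subsection{Remarks on the relation to earlier work}\label{sec:1.4}

For $n=3$ and no punctures, Qiu \cite{Qiu16} matched arcs with the \emph{reachable} spherical objects, and intersection formulas appear in \cite{QZ19,IQZ20}. Spherical objects of these categories also enter \cite[Section 4]{KSW26}, with which that special case of Example~1 should be compared. Classifications without a reachability assumption are known in settings of Dynkin type \cite{IU05,BDL23,HW22}, where spaces of stability conditions are also known to be connected \cite{QW18}.

Haiden \cite{Hai21} and Christ--Haiden--Qiu \cite{CHQ24} relate categories like $\cC$ to Fukaya categories of surfaces by a one-parameter deformation. They transfer stability conditions from the surface to $\cC$ and obtain a union of components. We go in the opposite direction. Our obstruction classes are Eisenbud operators \cite{Eis80}, used as in the lifting theory of \cite{ADS93}. See \cite{Eno26} for recent work on stability conditions and reduction modulo regular sequences.

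We rely on the classification of objects in Fukaya categories of surfaces by Haiden--Katzarkov--Kontsevich \cite{HKK17}. Takeda \cite{Tak22} proved, by cutting and gluing, that all stability conditions on a fully stopped surface are geometric. Our surfaces have cone points of finite angle and are not fully stopped. Lemma~\ref{lem:mukai} is an analogue of Mukai's lemma, and the flips of Section~\ref{sec:flips} are the splitting moves known from train tracks.

Theorem~\ref{intro3}(1) uses Qiu's description of the components of the flip graph \cite{Qiu24}. The examples in (2) are modelled on hyperelliptic components of strata of differentials. For disconnected spaces of stability conditions in other settings, see \cite{CHS23,Nor26}.

\subsection*{Structure of the paper}

Section~\ref{sec:objects} introduces the gentle algebra and the curve objects. Section~\ref{sec:morphisms} describes morphisms over the gentle algebra. Theorems~\ref{intro1}, \ref{intro2} and~\ref{intro3} are proved in Sections~\ref{sec:lift}, \ref{sec:stab} and~\ref{sec:conn}, respectively.

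\subsection*{Notation and conventions}

We work over an arbitrary field $k$. Gradings are cohomological, unlike in \cite{Chr21}. Modules are right modules and paths compose from right to left. We write $m(X,Y)$ for the least $i$ with $\Ext^i(X,Y)\neq0$, and put $m(X,Y)=\infty$ if there is none.

\section{Objects from curves}\label{sec:objects}

In Section~\ref{sec:algebras} we express $\cC$ through a quotient of a gentle algebra. Section~\ref{sec:tw} fixes notation for twisted complexes, and Section~\ref{sec:curves} defines the curve objects.

\subsection{The gentle algebra and its quotient}\label{sec:algebras}

Let $E$ be the set of all edges of $\cT$ in the relative case, and the set of internal edges in the non-relative case. Let $\Gamma$ be the graph with edges $E$. Its vertex set $\Delta$ consists of the vertices of $\cT$, called \emph{interior}, and in the relative case also of the endpoints of the external edges on $\partial\bS$, called \emph{boundary vertices}. Every edge of $\Gamma$ thus has two \emph{ends}. Let $\Sigma\subset\bS\setminus M$ be a compact thickening of $\Gamma$ with the boundary vertices on $\partial\Sigma$.

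A \emph{path} $p$ at an interior vertex rotates counterclockwise from an end of $\Gamma$ to an end of $\Gamma$. Its degree $|p|\geq0$ is the number of steps, counted in $\cT$. The path of degree $n$ from an end $h$ to itself is denoted $c_h$. At a boundary vertex there is only the trivial path. Let $A_u$ be the algebra spanned by the paths at $u\in\Delta$. We consider the graded algebras
\[
A\ \subset\ \widetilde A=\prod_{u\in\Delta}A_u\ \subset\ L .
\]
The gentle algebra $A$ is spanned by the nontrivial paths and the idempotents $e=1_h+1_{h'}$, where $h,h'$ are the two ends of $e\in E$. The algebra $L$ is obtained by inverting all nontrivial paths.

Choose signs $\eta_h=\pm1$ that are opposite at the two ends of each edge. Define an involution $\kappa$ of these algebras by $\kappa(p)=\eta_h\eta_{h'}p$ for a path $p$ from $h$ to $h'$. Put
\[
z=\sum_h\eta_h^n\,c_h\in A,\qquad B=A/zA,
\]
where the sum runs over the ends at interior vertices. The element $z$ has degree $n$, is not a zero divisor, and satisfies $\kappa(z)=z$ and $az=z\kappa^n(a)$ for all $a\in A$.

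\begin{lemma}\label{lem:koszul}
There is an equivalence $\cC\simeq\per(B)$ sending the simple module at $e$ to $eB$.
\end{lemma}

\begin{proof}
A basis of $B$ consists of the idempotents, the paths of degree $1,\dots,n-1$, and one element $c_{h'}=(-1)^{n-1}c_h$ for each internal edge with ends $h,h'$. If $h$ belongs to an external edge, then $c_h=0$ in $B$.

The generators of $\mathscr G$ are an arrow $a_p$ opposite to each path $p$ of degree $1,\dots,n-1$, and a loop $l_e$ at each internal edge. Put $\omega(p)=\sum(-1)^{|p''|-1}a_{p''}a_{p'}$, summed over the factorizations $p=p'p''$ into nontrivial paths. The differential in \cite[Section 3.3]{Chr21} reads
\[
d(a_p)=\omega(p),\qquad d(l_e)=\omega(c_{h'})+(-1)^{n-1}\omega(c_h).
\]
So $\mathscr G$ is the cobar construction of the coalgebra dual to $B$. By Koszul duality, the derived endomorphism algebra of the sum of the simple modules is quasi-isomorphic to $B$; compare \cite{CHQ24}. The Koszul signs arising in the dualization depend only on degrees, and are removed by the rescaling $p\mapsto(-1)^{|p|(|p|-1)/2}p$.
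\end{proof}

We identify $\cC$ with $\per(B)$ and write $\rho=-\otimes_AB\colon\per(A)\to\cC$.

\subsection{Twisted complexes}\label{sec:tw}

Let $R$ be $A$ or $B$. A \emph{twisted complex} $(V,\delta)$ consists of a finite dimensional graded space $V=\bigoplus_{e\in E}V_e$ and a degree $1$ endomorphism $\delta$ of $V\otimes_{k^E}R$ such that $\delta^2=0$ and $\delta$ is strictly triangular in some homogeneous basis. We view morphisms as matrices over $R$, with differential $Df=\delta f-(-1)^{|f|}f\delta$. The Hom complexes are bounded below and finite dimensional in each degree.

The entry of $\delta$ from a basis vector $x$ to a basis vector $y$ has degree $|x|+1-|y|$. A twisted complex is \emph{minimal} if all these entries have positive degree. Since $R$ is positively graded and $R^0=k^E$, every object of $\per(R)$ is isomorphic to a minimal twisted complex \cite{Sch11}, and $K_0(\per R)=\ZZ^E$.

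For $X=(V,\delta)$, put $X^\dagger=(V,-\kappa(\delta))$. Together with $f\mapsto(-1)^{|f|}\kappa(f)$, this defines an involutive autoequivalence of $\per(R)$ which commutes with $\rho$. We write $X^{(j)}=X$ for even $j$ and $X^{(j)}=X^\dagger$ for odd $j$.

\subsection{Curves}\label{sec:curves}

An \emph{arc} is a curve in $\Sigma$ with endpoints in $\Delta$ and interior in $\Sigma\setminus\Delta$ which is not homotopic to a constant. Arcs are taken up to homotopy and reversal. Pulling an arc tight presents it as a word
\[
e_1,p_1,e_2,\dots,p_{r-1},e_r .
\]
Here the $e_i$ are oriented edges, and $p_i$ is a nontrivial path which joins the head of $e_i$ and the tail of $e_{i+1}$, in one of the two directions. Closed curves in $\Sigma\setminus\Delta$ give cyclic words. We only consider primitive closed curves, and exclude the loops around punctures.

Take a basis vector $x_i\in V_{e_i}$ for each $i$, and let $\delta$ have the entries $p_i$. Then $\delta^2=0$, because consecutive paths meet an edge at opposite ends. A \emph{grading} of the curve is a choice of degrees $|x_i|$ for which $\delta$ has degree $1$. A closed curve admits a grading exactly when $\sum_i\pm(|p_i|-1)=0$, the sign being the direction of $p_i$. This sum is the winding number for the line field $\nu_\cT$ which is parallel to the sides of the $n$-gons and has an $n$-pronged singularity in each. For a closed curve, we also tensor $V$ with an indecomposable $k[x^{\pm1}]$-module of finite dimension and multiply one $p_i$ by $x$. We suppress this local system from the notation.

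\begin{definition}
The resulting twisted complex over $A$ is denoted $Y_\gamma$, and $M_\gamma=\rho(Y_\gamma)\in\cC$.
\end{definition}

\begin{remark}
This is the gluing recipe of \cite[Section 4.2]{Chr21} for the local value $k$, written in terms of complexes. A segment ending at a vertex contributes a simple module, and a segment turning around a vertex contributes a cone between two simple modules. We take the complexes as the definition and do not use perverse schobers.
\end{remark}

\begin{theorem}[{\cite[Theorem 4.3]{HKK17}}]\label{thm:hkk}
Every object of $\per(A)$ is a finite direct sum of objects $Y_\gamma$. These are indecomposable, and $Y_\gamma$ determines the graded curve and its local system.
\end{theorem}

To match the setting of \cite{HKK17}, regard the interior vertices as marked boundary circles. Add to $\Gamma$ one edge leading to each component of $\partial\Sigma$ that is disjoint from $\Delta$. This gives a full formal arc system, and $\per(A)$ consists of the objects whose minimal model avoids the added edges. Our gradings are those of \cite{HKK17} for the line field $\nu_\cT$.

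\begin{lemma}\label{lem:dagger}
$Y^\dagger\simeq Y$ for every $Y\in\per(A)$.
\end{lemma}

\begin{proof}
We may assume $Y=Y_\gamma$. Let $s_i$ be the value of $\eta$ at the head of $e_i$. Its value at the tail of $e_{i+1}$ is $-s_{i+1}$, so $-\kappa(p_i)=s_is_{i+1}p_i$. Hence $x_i\mapsto s_ix_i$ is an isomorphism.
\end{proof}

\section{Morphisms from intersections}\label{sec:morphisms}

Throughout this section we work in $\per(A)$. Let $\Phi=-\otimes_AL$, and let $I^i(X,Y)$ be the kernel of $\Phi$ on $\Ext^i(X,Y)$. The functor $\Phi$ only sees the endpoints of a curve, because all nontrivial paths are invertible in $L$. In particular, $\Phi Y_\gamma=0$ if and only if $\gamma$ is closed.

\subsection{Duality}

\begin{proposition}\label{prop:dual}
Let $X,Y\in\per(A)$.
\begin{enumerate}[(1)]
\item If $\Hom(Y,X)=0$, then $\Phi$ is surjective on $\Hom(X,Y)$ and injective on $\Ext^1(X,Y)$.
\item $\dim I^i(X,Y)=\dim I^{1-i}(Y,X)$ for all $i$.
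\end{enumerate}
\end{proposition}

\begin{proof}
Define $\tr\colon L\to k$ by $\tr(1_h)=\eta_h$ and by zero in nonzero degrees. The pairing $\tr(ab)$ is perfect in each degree, $A$ is its own orthogonal complement, and $\tr(ab)=\tr(b\,\kappa(a))$. Extend $\tr$ to matrices by summing over the diagonal.

Let $\mathcal L$ and $\mathcal L'$ be the Hom complexes over $L$ from $X$ to $Y$ and from $Y^\dagger$ to $X$. Let $\mathcal K\subset\mathcal L$ and $\mathcal K'\subset\mathcal L'$ be the subcomplexes of matrices over $A$. For $f\in\mathcal L^i$ and $g\in(\mathcal L')^{-i-1}$ we have
\[
\tr((Df)g)=\tr\big(fg\,\kappa(\delta_Y)\big)-(-1)^i\tr(f\delta_Xg)=-(-1)^i\tr(f\,Dg).
\]
So the projection $\mathcal L\to\mathcal L/\mathcal K$ is dual to the inclusion $\mathcal K'\to\mathcal L'$. We obtain an exact sequence
\[
\Ext^i(X,Y)\to\Ext^i(\Phi X,\Phi Y)\to\Ext^{-i}(Y^\dagger,X)^\vee\to\Ext^{i+1}(X,Y)\to\Ext^{i+1}(\Phi X,\Phi Y),
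\]
whose second map is dual to $\Phi$. Both claims follow from this and Lemma~\ref{lem:dagger}.
\end{proof}

\subsection{Angles and crossings}

We lift arcs to the universal cover of $\Sigma\setminus\Delta$, with ideal points added over $\Delta$. Pairs of lifts of $\gamma$ and $\gamma'$ are considered up to deck transformations. A \emph{crossing} is a pair of lifts with linked endpoints. Two arcs have no crossing exactly when they can be drawn with disjoint interiors. An arc is \emph{embedded} if it has no crossing with itself; its endpoints may coincide.

An \emph{angle} from $\gamma$ to $\gamma'$ is a pair of distinct lifts with a common endpoint, around which the second lift follows the first counterclockwise. In $\Sigma$, it is a rotation from an end of $\gamma$ to an end of $\gamma'$, which at an interior vertex may include full turns. The two lifts span an ideal triangle, whose third side we call the \emph{concatenation}.

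The following is well known, see \cite{HKK17,OPS18}. We include a proof because we need to keep track of $\Phi$.

\begin{proposition}\label{prop:hom}
Let $\gamma,\gamma'$ be graded arcs.
\begin{enumerate}[(1)]
\item $\Ext^*(Y_\gamma,Y_{\gamma'})$ has a homogeneous basis consisting of the angles, the crossings and, if the underlying arcs agree, a shift of the identity. The crossings span $I^*(Y_\gamma,Y_{\gamma'})$.
\item If one angle stops at the end where another starts, their composite is a nonzero multiple of the combined angle. No angle is an isomorphism.
\item The cone of an angle is the object of the concatenation. Up to scalars, the other two maps in the exact triangle are the other two angles of the ideal triangle.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The Hom complex has a basis of triples: a basis vector of each twisted complex, and a path or idempotent joining their edges. Each triple determines a pair of lifts, and the differential preserves this pair. So the Hom complex is a direct sum over pairs of lifts, and the same holds over $L$. We compute each summand in the tree covering $\Gamma$. There the lifts are embedded edge paths, and the ends at each vertex are linearly ordered. We label these ends by integers.

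At a vertex $u$, a lift restricts to the complex $[a,b]=(P_a\to P_b)$ if it passes through the ends $a<b$, and to $[a,\infty]=P_a$ if it stops at $u$. Here $P_a$ is the projective module of the end $a$. The Hom complex between two such restrictions has dimension at most four, and one reads off
\begin{equation}\label{eq:local}
\Ext^*([a,b],[a',b'])=\begin{cases}k&\text{if }a\leq a'<b\leq b'\text{ or }a'<a\leq b'<b,\\0&\text{otherwise.}\end{cases}
\end{equation}
View $[a,b]$ as a chord of the circle $\ZZ\cup\{\infty\}$. Then \eqref{eq:local} is nonzero exactly when the chords are equal, or linked, or share one endpoint around which the second follows the first. The generator has an identity component at each shared finite endpoint. It survives $\Phi$ exactly when $b=b'=\infty$. This settles the case of lifts which meet in a single vertex.

Suppose that the lifts share $r\geq1$ edges. By the exact sequence $0\to A\to\widetilde A\to k^E\to0$, the summand is computed by the map from the groups \eqref{eq:local} at the $r+1$ common vertices to the $r$ copies of $k$ at the common edges. Each of the $r-1$ inner vertices contributes $k$, mapping isomorphically to both adjacent copies. Each of the two outer vertices contributes either $0$, or $k$ mapping isomorphically to the adjacent copy. The cohomology is therefore $k$ if both outer vertices contribute or neither does, and is $0$ otherwise.

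An outer vertex at which both lifts stop always contributes. Any other outer vertex contributes exactly when, travelling outwards, the second lift leaves to the left of the first. So we get a class exactly when the lifts are equal, cross, or form an angle. In the first and last cases it is nonzero at a common endpoint and survives $\Phi$. For a crossing, the corresponding summand over $L$ is acyclic.

(2) The composite lies in the summand of the combined angle and is not killed by $\Phi$. The image of an angle under $\Phi$ involves only one of the two ends of each arc, so it is not invertible.

(3) We work in the tree. If the lifts share no edge, the cone is literally the complex of the concatenation. Otherwise, cancel the identity components along the common edges. This changes the remaining entries only at the vertex where the lifts separate. There the cone between two chords with a common endpoint is the chord joining their other endpoints. The other two maps of the exact triangle are nonzero because all three objects are indecomposable, so they are angles by (1).
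\end{proof}

\section{Curves from objects}\label{sec:lift}

The main result of this section is the following.

\begin{theorem}\label{thm:lift}
Let $X\in\cC$ satisfy $\Ext^i(X,X)=0$ for all $i\leq2-n$. Then $X\simeq\rho(Y)$ for an object $Y\in\per(A)$, unique up to isomorphism. In particular, $X$ is a direct sum of objects $M_\gamma$ in a unique way.
\end{theorem}

We compare morphisms over $A$ and $B$ in Section~\ref{sec:compare}, prove the theorem in Section~\ref{sec:prooflift}, and classify spherical objects in Section~\ref{sec:sph}.

\subsection{Comparison of morphisms}\label{sec:compare}

\begin{lemma}\label{lem:compare}
Let $Y,Y'\in\per(A)$ and $m=m(Y,Y')$. Then $m(\rho Y,\rho Y')=m$, and $\rho$ is bijective on $\Ext^i(Y,Y')$ for $i\leq m+n-2$. The functor $\rho$ is conservative.
\end{lemma}

\begin{proof}
Multiplying all entries by $z$ gives an exact sequence of Hom complexes
\begin{equation}\label{eq:ses}
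0\to\Hom^\bullet_A(Y,Y'^{(n)})[-n]\xrightarrow{\ z\ }\Hom^\bullet_A(Y,Y')\to\Hom^\bullet_B(\rho Y,\rho Y')\to0 .
\end{equation}
By Lemma~\ref{lem:dagger}, the first term has no cohomology below degree $m+n$. This gives the first two claims. Taking $Y'=Y$ shows that $\rho Y=0$ implies $Y=0$.
\end{proof}

The same sequence yields the intersection formula of \cite[Section 5]{Chr21} for arcs that need not be pure.

\begin{proposition}\label{prop:homC}
Let $\gamma,\gamma'$ be distinct arcs, with gradings, whose words contain only paths of degree less than $n$. Then $\Ext^*(M_\gamma,M_{\gamma'})$ is the direct sum of
\begin{itemize}
\item $k[-d]\oplus k[1-n-d]$ for each crossing, and each angle at a boundary vertex, of degree $d$;
\item $k[-d]$ for each angle of degree $d$ at an interior vertex that contains no full turn.
\end{itemize}
\end{proposition}

\begin{proof}
On a local complex $[a,b]$ with $b$ finite, multiplication by $z$ is null-homotopic through the path that completes $P_a\to P_b$ to a full turn. This path has positive degree, so the homotopy is defined over $A$. Hence, on a basis class from Proposition~\ref{prop:hom}, only a common interior endpoint of the lifts contributes to the map $z$ in \eqref{eq:ses}. So $z$ adds a full turn to each angle at an interior vertex and kills the other basis classes.
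\end{proof}

For odd $n$, the obstructions to lifting $X$ lie in $\Ext^*(X,X^\dagger)$, and we do not know in advance that $X^\dagger\simeq X$. The next lemma deals with this.

\begin{lemma}\label{lem:twist}
If $n$ is odd, then $m(X^\dagger,X')=m(X,X')$ for all $X,X'\in\cC$.
\end{lemma}

\begin{proof}
Write $X=(V,\delta)$, and lift $\delta$ to a strictly triangular matrix $\delta_1$ over $A$. Then $\delta_1^2=z\tau$ for a matrix $\tau$. Since $\delta_1$ commutes with $\delta_1^2$, we have $\kappa(\delta_1)\tau=\tau\delta_1$. It follows that
\[
Y=\left(V\oplus V[1-n],\ \begin{pmatrix}\delta_1&z\\-\tau&-\kappa(\delta_1)\end{pmatrix}\right)
\]
is a twisted complex over $A$; for triangularity, interleave the two bases. Reducing modulo $z$ gives exact triangles
\[
X^\dagger[1-n]\to\rho Y\to X,\qquad X[1-n]\to\rho(Y^\dagger)\to X^\dagger .
\]
Suppose that $m'=m(X^\dagger,X')<m(X,X')$, and put $i=m'+1-n$. By the first triangle, $\Ext^i(\rho Y,X')$ surjects onto $\Ext^{m'}(X^\dagger,X')\neq0$. By the second, $\Ext^i(\rho(Y^\dagger),X')$ lies between $\Ext^i(X^\dagger,X')=0$ and $\Ext^{m'}(X,X')=0$. This contradicts $Y^\dagger\simeq Y$. The reverse inequality follows by symmetry.
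\end{proof}

\subsection{The proof of Theorem~\ref{thm:lift}}\label{sec:prooflift}

\begin{proof}
Let $X=(V,\delta)$ be minimal. The hypothesis and Lemma~\ref{lem:twist} give
\begin{equation}\label{eq:obs}
\Ext^{2-jn}(X,X^{(jn)})=0\qquad\text{for all }j\geq1 .
\end{equation}
We construct lifts $\delta_j$ of $\delta$ to $A$ with $\delta_j^2\equiv0$ modulo $z^j$. Any lift serves as $\delta_1$.

Given $\delta_j$, write $\delta_j^2=z^j\tau$, where $\tau$ has degree $2-jn$. As $z$ is regular and $\delta_j$ commutes with its square, $\kappa^{jn}(\delta_j)\tau=\tau\delta_j$. This says that $\tau$ reduces to a cocycle from $X$ to $X^{(jn)}$. By \eqref{eq:obs} there is a matrix $u$ of degree $1-jn$ with
\[
\tau\equiv\kappa^{jn}(\delta_j)u+u\delta_j\pmod z .
\]
Then $\delta_{j+1}=\delta_j-z^ju$ satisfies $\delta_{j+1}^2\equiv0$ modulo $z^{j+1}$.

For large $j$ there are no nonzero matrices of degree $2-jn$, so $\delta_j^2=0$. The entries of $\delta_j$ of degree $1$ are those of $\delta$, and they preserve the degree of basis vectors. All other entries lower it. So $\delta_j$ is strictly triangular, and $Y=(V,\delta_j)$ is a twisted complex with $\rho Y=X$.

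If also $\rho Y'\simeq X$, then $m(Y,Y')\geq3-n$. By Lemma~\ref{lem:compare}, an isomorphism $\rho Y\to\rho Y'$ lifts to an isomorphism $Y\to Y'$. The last claim follows from Theorem~\ref{thm:hkk}.
\end{proof}

\begin{example}\label{ex:sharp}
In the relative case, let $h$ be the interior end of an external edge $e$, and write $c_h=p'p$ with $|p|=1$. Let $X$ have three basis vectors, of degrees $0,0,2-n$, with entries $p$ and $p'$. This is a twisted complex over $B$, since $c_h=0$ there. Its endomorphism complex lies in degrees $\geq2-n$.

The obvious lift $\delta_1$ has $\delta_1^2=z\tau$, where $\tau$ has the entry $\pm e$. If $X$ were in the image of $\rho$, uniqueness of minimal models would give a lift $\delta_1-zu$ with square zero. Then $\tau\equiv\kappa^n(\delta_1)u+u\delta_1$ modulo $z$. This is impossible, because all entries on the right have positive degree. So $X$ is not a sum of objects $M_\gamma$, and the bound in Theorem~\ref{thm:lift} is optimal.
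\end{example}

\subsection{Spherical and exceptional objects}\label{sec:sph}

\begin{corollary}\label{cor:sph}
The objects $X\in\cC$ for which $\Ext^*(X,X)$ is $k$ or $k\oplus k[-d]$ with $d\geq1$ are exactly the $M_\gamma$ with $\gamma$ a graded embedded arc with distinct endpoints. The object $M_\gamma$ is $n$-spherical, exceptional or $(n-1)$-spherical according as two, one or none of the endpoints are interior.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:lift} and Lemma~\ref{lem:compare}, $X\simeq\rho Y$ for some $Y=Y_\gamma$ with $\Hom(Y,Y)=k$ and no negative self-extensions. If $\gamma$ is closed, then $\Ext^*(Y,Y)=I^*(Y,Y)$ equals $k\oplus k[-1]$ by Proposition~\ref{prop:dual}(2). Then $\Ext^*(X,X)$ has dimension $4$ by \eqref{eq:ses}. So $\gamma$ is an arc, and $I^i(Y,Y)=0$ for $i\leq0$. By duality $I^*(Y,Y)=0$, so $\gamma$ is embedded.

Now let $\gamma$ be any embedded arc, and let $P(t)$ be the Poincar\'e series of $\Ext^*(Y_\gamma,Y_\gamma)$. On this space $\Phi$ is injective. If $\gamma$ has an interior endpoint, the map $z$ in \eqref{eq:ses} is therefore injective on cohomology, and $\Ext^*(M_\gamma,M_\gamma)$ has series $(1-t^n)P(t)$. If both endpoints are boundary vertices, this map is zero and the series is $(1+t^{n-1})P(t)$.

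For distinct endpoints, counting angles gives $P(t)=(1+t^n)/(1-t^n)$, $1/(1-t^n)$ and $1$ in the three cases. The resulting series are $1+t^n$, $1$ and $1+t^{n-1}$. For equal endpoints, the angles between the two ends raise the total dimension to $4$.
\end{proof}

\section{Graphs from stability conditions}\label{sec:stab}

An \emph{arc system} is a set of distinct embedded arcs without crossings. Its cardinality is bounded in terms of $(\Sigma,\Delta)$. A \emph{corner} of an arc system is an angle between two of its arcs which passes over no end of the system. Every angle is a composite of corners.

\begin{definition}[compare \cite{HKK17}]\label{def:S}
An \emph{S-graph} is a graded arc system $\cS$ whose union contains $\Delta$ and is a deformation retract of $\Sigma$, and all of whose corners have degree at least $1$.
\end{definition}

We use stability conditions in the sense of \cite{Bri07}, with central charge defined on $K_0=\ZZ^E$. Of local finiteness we only need that each $\cP(\phi)$ has finite length. Every object then has a filtration with stable factors of non-increasing phase. Its \emph{first} factor maps to the object, and the object maps to its \emph{last} factor. Their phases are denoted $\phi^+$ and $\phi^-$.

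\begin{theorem}\label{thm:stab}
\begin{enumerate}[(1)]
\item For an S-graph $\cS$, the objects $M_\gamma$ with $\gamma\in\cS$ are the simple objects of a finite length heart $\cH_\cS$ of a bounded t-structure on $\cC$.
\item Let $(Z,\cP)\in\Stab(\cC)$, and let $\theta$ be a real number which is not the phase of a stable object. Then $\cP((\theta,\theta+1])=\cH_\cS$ for an S-graph $\cS$.
\end{enumerate}
\end{theorem}

Only countably many $\theta$ are excluded, since $Z(K_0)$ is countable. In Section~\ref{sec:reduce} we pass to $\per(A)$. In Sections~\ref{sec:factors} and~\ref{sec:triangles} we construct a triangulation by stable arcs, which we simplify in Section~\ref{sec:flips}. The proof is completed in Section~\ref{sec:proofstab}.

\subsection{Reduction to the gentle algebra}\label{sec:reduce}

\begin{lemma}\label{lem:transfer}
Let $(Z,\cP)\in\Stab(\cC)$ and $\cP'(\phi)=\rho^{-1}\cP(\phi)$. Then $(Z,\cP')$ is a stability condition on $\per(A)$, and $\rho\colon\cP'(\phi)\to\cP(\phi)$ is an equivalence for all $\phi$.
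\end{lemma}

\begin{proof}
Semistable objects have no negative self-extensions. So Theorem~\ref{thm:lift} and Lemma~\ref{lem:compare} give the equivalences, and the vanishing of morphisms from higher to lower phase.

Let $0\neq Y\in\per(A)$, and let $\rho Y_1\to\rho Y$ be the first Harder--Narasimhan factor of $\rho Y$. Then $m(\rho Y_1,\rho Y)=0$, so this map lifts to $Y_1\to Y$. The image of its cone under $\rho$ has one factor fewer. As $\rho$ is conservative, induction gives a Harder--Narasimhan filtration of $Y$.
\end{proof}

For the rest of this section we fix such a stability condition on $\per(A)$. We identify graded arcs with their objects. Membership in an arc system is understood up to shift.

\subsection{Stable factors of arcs}\label{sec:factors}

Let $\alpha,\beta$ be stable arcs. The \emph{size} of an angle $\alpha\to\beta[d]$ is $\phi(\beta)+d-\phi(\alpha)$. Sizes add under composition. They are positive, because a nonzero map between stable objects of equal phase is an isomorphism.

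\begin{lemma}\label{lem:mukai}
\begin{enumerate}[(1)]
\item Stable arcs are embedded.
\item Every stable factor of an arc is an arc.
\item If an arc $X$ does not cross a stable arc $Y$, then no stable factor of $X$ crosses $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Nonzero endomorphisms of a stable arc $Y$ are invertible, and $\Phi Y\neq0$. So $I^i(Y,Y)=0$ for $i\leq0$, and hence for all $i$ by Proposition~\ref{prop:dual}(2).

(2) If $\Phi U=0$, then Proposition~\ref{prop:dual}(2) gives, for every object $U'$,
\begin{equation}\label{eq:closed}
\dim\Ext^1(U,U')=\dim\Hom(U',U),\qquad\dim\Ext^1(U',U)=\dim\Hom(U,U').
\end{equation}
Suppose that an arc $X$ has a stable factor $W$ of phase $\phi$ which is a closed curve. By \eqref{eq:closed}, $W$ has no extensions with any other simple object of $\cP(\phi)$. So the Harder--Narasimhan factor $X_\phi$ has a nonzero direct summand $U$ filtered by copies of $W$.

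Again by \eqref{eq:closed}, $\Ext^1(X_{<\phi},U)=0=\Ext^1(U,X_{>\phi})$. Hence the inclusion $U\to X_\phi$ lifts to $X_{\geq\phi}$, and the projection $X_{\geq\phi}\to X_\phi\to U$ extends to $X$. So $U$ is a direct summand of $X$. This is impossible, as $X$ is indecomposable and $\Phi X\neq0$.

(3) Suppose that a stable factor $W$ crosses $Y$. After shifting $Y$, there is a nonzero $f\in I^0(W,Y)$, and $I^1(Y,W)\neq0$ by duality. Neither of these spaces contains an isomorphism, so
\[
\phi(W)<\phi(Y)<\phi(W)+1 .
\]
The filtration of $X$ gives exact triangles $X''\to X'\to W$ and $X'\to X\to Q$ with $\phi^-(X'')\geq\phi(W)\geq\phi^+(Q)$. Since $\Hom(X''[1],Y)=0$, the composite $f'\colon X'\to W\to Y$ is nonzero. It is killed by $\Phi$.

Since $\Hom(Y,Q)=0$, Proposition~\ref{prop:dual}(1) applies to the pair $Q,Y$. The composite $Q[-1]\to X'\to Y$ is killed by $\Phi$, so it vanishes, and $f'$ extends to some $g\colon X\to Y$. The map $\Phi g$ vanishes on $\Phi X'$, so it factors through a map $\Phi Q\to\Phi Y$. This last map comes from some $g'\colon Q\to Y$. Subtracting $X\to Q\xrightarrow{g'}Y$ from $g$ gives an extension of $f'$ lying in $I^0(X,Y)$. It is nonzero, so $X$ crosses $Y$.
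\end{proof}

\subsection{Triangulations by stable arcs}\label{sec:triangles}

Let $\cA$ be a system of stable arcs, and let $f\colon\alpha\to\beta$ be a corner of size less than $1$, with shifts chosen so that $f$ has degree $0$. The size is not an integer, so $\alpha$ and $\beta$ are distinct arcs. Hence $C=\cone(f)$ is an embedded arc which does not cross $\cA$. We call the ends of $\alpha$ and $\beta$ not involved in $f$ their \emph{far ends}.

The stable factors of $C$ have phases in $[\phi(\beta),\phi(\alpha)+1]$, an interval of length less than $1$. The number $Z(C)=Z(\beta)-Z(\alpha)$ has a phase $\psi(C)$ satisfying
\begin{equation}\label{eq:psi}
\phi(\beta)<\psi(C)<\phi(\alpha)+1,\qquad\phi^-(C)\leq\psi(C)\leq\phi^+(C).
\end{equation}

\begin{lemma}\label{lem:neighbour}
Suppose that $C$ is not stable. If its first factor $G$ lies in $\cA$, then $\cA$ has a corner $G\to\alpha[1]$ of degree $0$ at the far end of $\alpha$. If its last factor $G'$ lies in $\cA$, then $\cA$ has a corner $\beta\to G'$ of degree $0$ at the far end of $\beta$.
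\end{lemma}

\begin{proof}
Since $G$ and $C$ are distinct and do not cross, there is an angle $G\to C$ of degree $0$. If it stops at the end of $C$ next to $\beta$, then it factors through the angle $\beta\to C$. This gives $\phi(G)\leq\phi(\beta)$, contradicting \eqref{eq:psi}. So it stops at the end next to $\alpha$.

If it passed over an end of $\cA$, it would factor through a stable arc of larger phase than $G$. This contradicts $\phi(G)=\phi^+(C)$. So its composite with $C\to\alpha[1]$ is a corner of $\cA$. The second claim is dual.
\end{proof}

By a \emph{triangle} of $\cA$ we mean a complementary region which is a disc bounded by three arcs, and whose three corners have sizes adding up to $1$.

\begin{proposition}\label{prop:max}
Let $\cA$ be a maximal system of stable arcs.
\begin{enumerate}[(1)]
\item $\cA$ generates $\per(A)$ as a triangulated category.
\item Every corner of $\cA$ of size less than $1$ belongs to a triangle.
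\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mukai} and maximality, all stable factors of an arc that does not cross $\cA$ lie in $\cA$.

(1) The edges of $\Gamma$ generate, so it suffices to generate each embedded arc $\gamma$. We induct on its number of crossings with $\cA$; the case of no crossings has just been treated. If $\alpha\in\cA$ crosses $\gamma$, follow $\alpha$ from an endpoint until it first meets $\gamma$. Cut $\gamma$ there, and join both pieces to that endpoint along $\alpha$. This gives two embedded arcs with fewer crossings, and $\gamma$ is their concatenation. Now apply Proposition~\ref{prop:hom}(3).

(2) Let $f\colon\alpha\to\beta$ and $C$ be as above. If $C$ is stable, it lies in $\cA$. Then $\alpha,\beta,C$ bound a region with corners of sizes $\phi(\beta)-\phi(\alpha)$, $\psi(C)-\phi(\beta)$ and $\phi(\alpha)+1-\psi(C)$, as required.

Suppose that $C$ is not stable. Let $G\to C$ be its first factor, with cone $Q\neq0$. Corners have positive size, so Lemma~\ref{lem:neighbour} gives $\phi(\beta)<\phi^-(C)$ and $\phi(G)<\phi(\alpha)+1$. Thus all phases of $Q$ lie in $(\phi(\beta),\phi(\beta)+1)$, and
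\begin{equation}\label{eq:Q}
\im\big(Z(Q)/Z(\beta)\big)>0 .
\end{equation}
The corner $G[-1]\to\alpha$ also has size less than $1$. Let $D$ be its cone. With respect to this corner, the far end of $\alpha$ is the end where $f$ starts.

If $D$ is stable, then $\alpha\to D$ is a corner at that end, so $D=\beta$. If not, Lemma~\ref{lem:neighbour} shows that the last factor of $D$ is $\beta$. In both cases \eqref{eq:psi} gives
\[
\phi(\beta)\leq\psi(D)<\phi(G)<\phi(\beta)+1,
\]
so $\im(Z(D)/Z(\beta))\geq0$. But $Z(D)=Z(\alpha)+Z(G)=Z(\beta)-Z(Q)$, which contradicts \eqref{eq:Q}.
\end{proof}

\subsection{Flips}\label{sec:flips}

After a rotation, we assume that $\theta=0$. We shift all stable arcs to have phase in $(0,1)$, and define the \emph{height} of such an arc as $\im Z>0$. Angles between them then have degree at least $0$, and those of degree $0$ have size less than $1$.

The degrees of the three corners of a triangle add up to $1$. So its sides form a short exact sequence $0\to\alpha\to\lambda\to\beta\to0$ in the heart. We call $\lambda$ the \emph{long side}. Its height is the sum of the other two heights. By Proposition~\ref{prop:max}, each corner of degree $0$ of a maximal system lies in a triangle, and exactly one of its two sides is the long side of that triangle.

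\begin{lemma}\label{lem:flip}
Let $\cA$ be a maximal system of stable arcs, and let $\lambda\in\cA$ be the long side of two triangles. The other diagonal $C$ of the quadrilateral they form is stable and has smaller height than $\lambda$. Replacing $\lambda$ by $C$ gives a maximal system, in which the quadrilateral consists of two triangles.
\end{lemma}

\begin{proof}
Write the triangles as $\alpha\to\lambda\to\beta'$ and $\alpha'\to\lambda\to\beta$. The composites $f\colon\alpha\to\beta$ and $f'\colon\alpha'\to\beta'$ are the corners of $\cA\setminus\{\lambda\}$ at the two ends of $\lambda$. Both have degree $0$, and hence size less than $1$. By the octahedral axiom, $C\simeq\cone(f)\simeq\cone(f')$.

Suppose that $C$ is not stable. By Lemma~\ref{lem:mukai}, its first factor $G$ is an arc that does not cross $\cA\setminus\{\lambda\}$. The only such arc crossing $\lambda$ is $C$, so $G\in\cA$ by maximality. We have $\phi(\alpha)<\phi(\lambda)<\phi(\beta)$, so no shift of $\lambda$ has phase in $[\phi(\beta),\phi(\alpha)+1]$. Hence $G\in\cA\setminus\{\lambda\}$.

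Now Lemma~\ref{lem:neighbour}, applied to this system and $f$, gives $G=\beta'$. So $\phi(\beta')=\phi^+(C)\geq\psi(C)$, which contradicts \eqref{eq:psi} for $f'$. Thus $C$ is stable.

The height of $C$ is $|\im Z(\beta)-\im Z(\alpha)|<\im Z(\lambda)$. Any further stable arc compatible with the new system would avoid the quadrilateral and be compatible with $\cA$. So the new system is maximal.
\end{proof}

\begin{lemma}\label{lem:terminate}
There is no infinite sequence of flips as in Lemma~\ref{lem:flip}.
\end{lemma}

\begin{proof}
Realize each triangle of the initial system as the Euclidean triangle whose side vectors are the central charges of its sides. Glue these along common sides to a compact flat surface $F$. A flip replaces one diagonal of a convex Euclidean quadrilateral by the other. So all later triangles are straight triangles in the same surface $F$, with the same set of vertices. There are only finitely many straight segments of bounded length between these vertices.

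Suppose that the sequence is infinite, and let a new diagonal inherit the label of the old one. Call a label \emph{active} if it is flipped infinitely often. After discarding finitely many steps, no other label is flipped.

Consider a triangle, at any time, with an inactive side $W$. If $W'$ is another of its sides, then $\im Z(W')$ is bounded, because heights only decrease. The number $|\im(\overline{Z(W)}Z(W'))|$ is bounded by twice the area of $F$. Since $\im Z(W)\neq0$, these two bounds give a bound on $|Z(W')|$. So the height of $W'$ lies in a fixed finite set. The height of an active label strictly decreases infinitely often, so it eventually leaves this set for good.

At a late time, therefore, a triangle with one active side has three active sides. Moreover, an active arc has triangles on both sides. The union of the triangles with active sides is thus nonempty, open and closed in $\Sigma\setminus\Delta$, and it misses $\partial\Sigma\setminus\Delta$. This is impossible, since $\Sigma\setminus\Delta$ is connected and has nonempty boundary.
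\end{proof}

\subsection{The proof of Theorem~\ref{thm:stab}}\label{sec:proofstab}

We use a standard fact. Suppose that finitely many objects generate a triangulated category, and that their only morphisms of degree $\leq0$ are the scalar multiples of the identities. Then they are the simple objects of a finite length heart. Indeed, in a filtration by their shifts, adjacent factors can be swapped or cancelled until the shifts are non-increasing, and then \cite[Lemma 3.2]{Bri07} applies. By Lemma~\ref{lem:compare}, $\rho$ sends such a \emph{simple-minded collection} in $\per(A)$ to one in $\cC$.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
(1) All angles of $\cS$ have positive degree, and every arc is an iterated concatenation of arcs of $\cS$. By Proposition~\ref{prop:hom}, $\cS$ is a simple-minded collection.

(2) By Lemmas~\ref{lem:flip} and~\ref{lem:terminate}, there is a maximal system $\cA$ of stable arcs in which no arc is the long side of two triangles. Let $\cS\subset\cA$ consist of the arcs that are not the long side of any triangle. By induction on the height, every arc of $\cA$ is an iterated extension of arcs of $\cS$. So $\cS$ generates $\per(A)$, by Proposition~\ref{prop:max}(1).

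Suppose that there is an angle of degree $0$ between arcs of $\cS$. It is a composite of corners $\alpha_0\to\alpha_1\to\dots\to\alpha_r$ of $\cA$, all of degree $0$. As $\alpha_0\in\cS$, the long side at the first corner is $\alpha_1$. The second corner lies on the other side of $\alpha_1$, so its long side is $\alpha_2$. Continuing, we find that $\alpha_r$ is a long side, which contradicts $\alpha_r\in\cS$.

So all angles of $\cS$ have positive degree, and $\cS$ is a simple-minded collection. The heart generated by $\rho(\cS)$ is contained in $\cP((0,1])$, and hence equal to it.

It remains to show that $\cS$ is a spine. Its classes form a basis of $K_0=\ZZ^E$. Reduction modulo $2$ sends $Y_\gamma$ to the class of $\gamma$ in $H_1(\Sigma,\Delta;\mathbb F_2)=\mathbb F_2^E$, so the arcs of $\cS$ form a basis of this group. If $N$ is a regular neighbourhood of $\Delta\cup\bigcup\cS$, it follows that $H_*(\Sigma,N;\mathbb F_2)=0$. By excision, each component of the closure of $\Sigma\setminus N$ has the homology of its intersection with $N$. It is thus an annulus meeting $N$ in one boundary circle, or a disc meeting $N$ in an interval. So $\Sigma$ retracts onto $N$ by a deformation, and $\cS$ is an S-graph.
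\end{proof}

\section{Connected components}\label{sec:conn}

In this section we consider the non-relative case. The stability conditions with heart $\cH_\cS$ form a connected set, the \emph{chamber} of $\cS$. By Theorem~\ref{thm:stab}, every component of $\Stab(\cC)$ contains a chamber.

\begin{theorem}\label{thm:conn}
\begin{enumerate}[(1)]
\item If $n=3$ and $\partial\bS\neq\emptyset$, then $\Stab(\cC)$ is connected.
\item Let $n\geq3$. Let $\cT$ have two vertices $v,w$, joined by edges $e_1,e_2,e_3$ in the same cyclic order at both, and $n-3$ external edges between $e_3$ and $e_1$ at each vertex. Then $\Stab(\cC)$ is disconnected.
\end{enumerate}
\end{theorem}

\subsection{Flips of decorated triangulations}

Let $n=3$. We consider trivalent spanning graphs $\cT'$ of $\bS$ with vertex set $\Delta$, up to isotopy fixing $\Delta$. These are dual to the decorated triangulations of \cite{Qiu16}. We say that $\cT'$ \emph{carries} an S-graph $\cS$ if $\cS$ consists of the internal edges of $\cT'$, and the degree of each corner is its number of steps in $\cT'$. The S-graphs carried by $\cT$ are the shifts of the standard one.

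The \emph{forward flip} at an internal edge $e$ is defined as follows. At each end of $e$, take the preceding end in the counterclockwise order. Unless it belongs to $e$, slide it along $e$ to the other end of $e$. Backward flips are the inverse moves.

\begin{lemma}\label{lem:tilt}
If $\cT'$ carries an S-graph $\cS'$, then each flip of $\cT'$ carries an S-graph whose chamber lies in the same component as that of $\cS'$.
\end{lemma}

\begin{proof}
We treat a forward flip; backward flips are dual. Sliding an end of an internal edge $a$ along $e$ replaces $a$ by the extension $e\to a'\to a$ given by the corner of degree $1$. By Proposition~\ref{prop:hom}, the new end follows $e$ at a corner of degree $0$. Now replace $e$ by $e[1]$. This raises by one the degrees of the corners from $e$ to other edges, and lowers by one those from other edges to $e$. The result is an S-graph $\cS''$ carried by the flipped graph.

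Choose the stability condition with heart $\cH_{\cS'}$ which has $Z(M_e)=\exp(i\pi\varepsilon)$, and $Z=i$ on the other simple objects. Each simple object $N\neq M_e[1]$ of $\cH_{\cS''}$ lies in $\cH_{\cS'}$, has length at most $3$ there, and satisfies $\Hom(N,M_e)=0$. So every nonzero quotient of $N$ has a composition factor other than $M_e$. For small $\varepsilon>0$ it therefore has phase greater than $2\varepsilon$. Hence $\cH_{\cS''}=\cP((2\varepsilon,1+2\varepsilon])$, and a rotation joins the two chambers.
\end{proof}

Let $\operatorname{SBr}$ be the braid group of the points $\Delta$ in $\bS\setminus M$. The Abel--Jacobi map $\AJ\colon\operatorname{SBr}\to H_1(\bS;\ZZ)$ sends a braid to the sum of its strands. Here the punctures are filled in.

\begin{theorem}[{\cite[Theorem 1.1]{Qiu24}}]\label{thm:qiu}
Suppose that $\partial\bS\neq\emptyset$. If $b\in\operatorname{SBr}$ and $\AJ(b)=0$, then $\cT$ and $b\cT$ are related by a sequence of flips.
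\end{theorem}

In \cite{Qiu24} this is phrased in terms of the space of framed quadratic differentials, which has the flip graph as a skeleton. For unpunctured surfaces it also follows from \cite[Corollary 4.17]{KQ20} and \cite[Lemma 5.7]{BMQS24}.

\subsection{The proof of Theorem~\ref{thm:conn}}

\begin{proof}[Proof of (1)]
Each graph $\cT'$ defines a line field $\nu_{\cT'}$ on $\bS\setminus(M\cup\Delta)$, tangent to the boundary. The winding number of a curve that is closed or ends on $\partial\bS$ is $\sum\pm(|p_i|-1)$, computed from its word in $\cT'$. The line fields $\nu_{\cT'}$ and $\nu_\cT$ have the same winding numbers around all points of $M\cup\Delta$. Their difference is therefore a class
\[
[\cT']\in H^1(\bS,\partial\bS;\ZZ)\cong H_1(\bS;\ZZ).
\]
This class has the following properties.
\begin{enumerate}[(a)]
\item Flips do not change it. Indeed, the degree computation in Lemma~\ref{lem:tilt} applies equally to the external edges, and leaves their gradings at $\partial\bS$ unchanged.
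\item $[b\cT]=\pm\AJ(b)$. Indeed, a turn by $\ell$ steps around a vertex contributes $\ell-1$ to the winding number, while passing on the other side contributes $-(3-\ell-1)=\ell-2$. So the winding number changes by one whenever a point of $\Delta$ crosses the curve.
\item Moving all external edges on a boundary component $\partial_j$ past one marked point adds $\pm[\partial_j]$. Indeed, this changes by one the winding number at each end of a curve on $\partial_j$.
\end{enumerate}

Let $\cS$ be an S-graph. The degrees of its corners add up to $3$ at each vertex. Insert $d-1$ external edges into each corner of degree $d$, which gives a trivalent graph. The degrees of angles are intersection indices for $\nu_\cT$, so this graph assigns the same winding numbers to closed curves as $\cT$ does.

Apply this to the boundary circles of $\Sigma$. No external edge faces a puncture, and the number of external edges facing $\partial_j$ is the number of marked points on $\partial_j$. We can therefore attach them in order to the boundary segments, and obtain a spanning graph $\cT'$ which carries $\cS$.

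The class $[\cT']$ vanishes on closed curves, so it is a linear combination of the classes $[\partial_j]$. By (c), we can choose the attachment so that $[\cT']=0$. Any two ideal triangulations of $\bS$ are related by flips \cite{Hat91}. So flips take $\cT'$ to $b\cT$ for some $b\in\operatorname{SBr}$. By (a) and (b), $\AJ(b)=0$. By Theorem~\ref{thm:qiu} and Lemma~\ref{lem:tilt}, the chamber of $\cS$ lies in the component of a shift of the standard chamber. Shifts are realized by rotations, so all chambers lie in one component.
\end{proof}

\begin{proof}[Proof of (2)]
Here $\Sigma$ is a torus with one boundary circle. Let $\iota$ be the orientation-preserving involution of $\Sigma$ that exchanges $v$ and $w$ and reverses each $e_i$. It preserves the degrees of paths. Taking $\eta=1$ at $v$ and $\eta=-1$ at $w$, we see that it induces an automorphism of $A$ which fixes the idempotents and sends $z$ to $\pm z$. So it acts on $\cC$, trivially on $K_0$, and sends $M_\gamma$ to $M_{\iota\gamma}$.

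The space $\Stab(\cC)$ is Hausdorff, and the central charge is a locally injective, $\iota$-invariant map on it \cite{Bri07}. Hence the fixed locus of $\iota$ is open and closed. It contains the standard chamber. It suffices to find an S-graph whose heart is not $\iota$-invariant.

Let $\xi$ be a simple closed curve that separates $v$ and $\partial\Sigma$ from $w$ and the handle. Since $\xi$ is separating, the Dehn twist $T_\xi$ preserves the winding numbers of all closed curves. It thus preserves the homotopy class of $\nu_\cT$ on $\Sigma\setminus\Delta$, and $\cS=T_\xi(\Gamma)$ is an S-graph for a suitable grading.

Suppose that $\cH_\cS$ is $\iota$-invariant. Its simple objects have distinct classes in $K_0$, so $\iota$ fixes each of them. By the uniqueness in Theorem~\ref{thm:lift}, $\iota$ preserves each arc $T_\xi(e_i)$. Then $T_\xi^{-1}\iota T_\xi$ reverses each $e_i$, just as $\iota$ does. As $\Gamma$ is a spine, these two maps are isotopic, where $\partial\Sigma$ is treated as a puncture. It follows that $T_\xi=T_{\iota\xi}$ in the mapping class group of the torus with three punctures.

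But $\xi$ and $\iota\xi$ are essential curves enclosing different pairs of punctures, so their Dehn twists are distinct. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{BMQS24}

\bibitem[ADS93]{ADS93} M.~Auslander, S.~Ding, \O.~Solberg, \emph{Liftings and weak liftings of modules}, J. Algebra 156 (1993).

\bibitem[BDL23]{BDL23} A.~Bapat, A.~Deopurkar, A.~Licata, \emph{Spherical objects and stability conditions on 2-CY quiver categories}, Math. Z. 303 (2023).

\bibitem[BMQS24]{BMQS24} A.~Barbieri, M.~M\"oller, Y.~Qiu, J.~So, \emph{Quadratic differentials as stability conditions: collapsing subsurfaces}, arXiv:2212.08433.

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[BS15]{BS15} T.~Bridgeland, I.~Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).

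\bibitem[CHS23]{CHS23} W.~Chang, F.~Haiden, S.~Schroll, \emph{Braid group actions on branched coverings and full exceptional sequences}, arXiv preprint (2023).

\bibitem[Chr21]{Chr21} M.~Christ, \emph{Geometric models for the derived categories of Ginzburg algebras of $n$-angulated surfaces via local-to-global principles}, arXiv preprint (2021).

\bibitem[CHQ23]{CHQ23} M.~Christ, F.~Haiden, Y.~Qiu, \emph{Perverse schobers, stability conditions and quadratic differentials I}, arXiv:2303.18249.

\bibitem[CHQ24]{CHQ24} M.~Christ, F.~Haiden, Y.~Qiu, \emph{Perverse schobers, stability conditions and quadratic differentials II: relative graded Brauer graph algebras}, arXiv:2407.00154.

\bibitem[Eis80]{Eis80} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[Eno26]{Eno26} I.~Enomoto, \emph{Non-commutative crepant resolutions and stability conditions via reduction modulo regular sequences}, arXiv:2611.41485.

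\bibitem[Hai21]{Hai21} F.~Haiden, \emph{3-d Calabi--Yau categories for Teichm\"uller theory}, arXiv:2104.06018.

\bibitem[HKK17]{HKK17} F.~Haiden, L.~Katzarkov, M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[HW22]{HW22} W.~Hara, M.~Wemyss, \emph{Spherical and semibrick classifications}, arXiv preprint (2022).

\bibitem[Hat91]{Hat91} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).

\bibitem[IQZ20]{IQZ20} A.~Ikeda, Y.~Qiu, Y.~Zhou, \emph{Graded decorated marked surfaces: Calabi--Yau-$\mathbb X$ categories of gentle algebras}, arXiv preprint (2020).

\bibitem[IU05]{IU05} A.~Ishii, H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. 71 (2005).

\bibitem[KSW26]{KSW26} A.~Keating, I.~Smith, M.~Wemyss, \emph{Splitting symplectic monodromy}, SIGMA (2026), Paper 080, arXiv:2601.20438.

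\bibitem[KQ20]{KQ20} A.~King, Y.~Qiu, \emph{Cluster exchange groupoids and framed quadratic differentials}, Invent. Math. 220 (2020).

\bibitem[Nor26]{Nor26} A.~Nordskova, \emph{Disconnected Stab(X) and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[OPS18]{OPS18} S.~Opper, P.-G.~Plamondon, S.~Schroll, \emph{A geometric model for the derived category of gentle algebras}, arXiv:1801.09659.

\bibitem[Qiu16]{Qiu16} Y.~Qiu, \emph{Decorated marked surfaces: spherical twists versus braid twists}, Math. Ann. 365 (2016).

\bibitem[Qiu24]{Qiu24} Y.~Qiu, \emph{Moduli spaces of quadratic differentials: Abel--Jacobi map and deformation}, arXiv:2403.10265.

\bibitem[QW18]{QW18} Y.~Qiu, J.~Woolf, \emph{Contractible stability spaces and faithful braid group actions}, Geom. Topol. 22 (2018).

\bibitem[QZ19]{QZ19} Y.~Qiu, Y.~Zhou, \emph{Decorated marked surfaces II: intersection numbers and dimensions of Homs}, Trans. Amer. Math. Soc. 372 (2019).

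\bibitem[Sch11]{Sch11} O.~Schn\"urer, \emph{Perfect derived categories of positively graded DG algebras}, Appl. Categ. Structures 19 (2011).

\bibitem[Tak22]{Tak22} A.~Takeda, \emph{Relative stability conditions on Fukaya categories of surfaces}, Math. Z. 301 (2022), arXiv:1811.10592.

\end{thebibliography}

\end{document}
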